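\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conj}{Conjecture}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title{When is a symmetric closed surface rigid?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gluck's theorem from 1975 says that almost every triangulated sphere
in 3D is infinitesimally rigid. This paper proves the corresponding
statement for smooth closed surfaces of arbitrary genus, and shows
that it survives the imposition of any finite point group. Among the
smooth embedded surfaces with a given symmetry, a generic one, in the
sense of Baire, has no non-trivial infinitesimal flex, symmetric or
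otherwise. Without symmetry this holds for all flexes with
square-integrable second derivatives. The same method applies to
symmetric pin-jointed frameworks on triangulated surfaces, subject to a
local condition at each joint. For these frameworks the
symmetry-extended Maxwell rule is generically exact.
\end{abstract}

\section{Introduction}

This paper concerns closed surfaces in $\R^3$, regarded as structures.
A triangulated surface is a pin-jointed framework, and a smooth surface
is an inextensible shell. In either case the structure is
\emph{infinitesimally rigid} if the only velocity fields that preserve
lengths in the surface to first order are those of rigid-body motions.
We ask whether this is the typical behaviour, and whether it remains
typical when the surface is required to be symmetric.

Convex triangulated polyhedra are infinitesimally rigid (Dehn, 1916),
as are smooth surfaces of positive curvature (Blaschke, 1921). Without
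convexity there are exceptions, both polyhedral (Bricard, 1897;
Connelly, 1977) and smooth (Cohn-Vossen, 1929). Gluck (1975) showed
that the exceptions are rare among triangulated spheres, and Fogelsanger
(1988) extended this to all triangulated surfaces. For smooth non-convex
surfaces, rigidity theorems are available for special classes, such as
those of Alexandrov (1938) and Nirenberg (1963); see Spivak (1979) and
Ivanova-Karatopraklieva and Sabitov (1995) for surveys. To our
knowledge, no smooth counterpart of Gluck's theorem has been proved,
even for spheres. One difficulty is that the equation for a flex changes
type with the sign of the curvature, so that elliptic theory does not
apply.

Symmetric structures are themselves exceptional, and generic theorems
say nothing about them. Fowler and Guest (2000) gave a symmetry version
of Maxwell's counting rule, and Connelly et al.\ (2009) derived from it
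necessary conditions for a symmetric framework to be isostatic. They
asked when such conditions are sufficient. Their 3D examples come from
convex polyhedra, because the rule cannot exclude a mechanism that is
paired with a state of self-stress of the same symmetry. The closest
sufficiency result that we know is due to Cruickshank, Jackson and
Tanigawa (2025). It treats triangulated surfaces with a free action of
a group of order two.

We prove two theorems, each valid for every genus and every finite point
group. The main one, Theorem~\ref{thm:smooth}, states that \emph{a
generic smooth closed surface with given symmetry is infinitesimally
rigid}. Taking the trivial group gives the smooth form of Gluck's
theorem. Theorem~\ref{thm:poly} gives the same conclusion for
triangulated surfaces under a local hypothesis, which is satisfied by
embedded polyhedra whose triangulation is fine enough. The group may fix
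joints and bars, and flexes are never assumed to be symmetric.

Both proofs rest on the classical fact that a flex of a closed oriented
surface determines a self-stress, through its field of rotation vectors.
A flex that survives perturbation of the surface must be orthogonal, in
a suitable sense, to its own self-stress. This gives an extra equation
at every point, and the extra equation is contradicted by a local
argument. The quadratic expression that appears is the one in Blaschke's
proof for convex surfaces. Removing a kernel by perturbation is also
familiar from elliptic problems (Uhlenbeck, 1976). Here it is done
without any Fredholm property, and the local argument does not need
positive curvature.

For smooth surfaces our conclusion is infinitesimal. It excludes finite
flexes that depend analytically on time, but we do not exclude all
continuous flexes.

Section~\ref{sec:back} sets out the definitions and shows why some
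restrictions are needed. Section~\ref{sec:cond} derives the extra
equation. Section~\ref{sec:suff} proves the two theorems and gives their
consequences.

\section{Background}\label{sec:back}

\subsection{Symmetric surfaces}

Throughout, $S$ is a closed connected oriented surface of genus
$\gamma$. A finite subgroup $\G$ of $O(3)$ acts faithfully on $S$,
simplicially if $S$ is triangulated and smoothly otherwise. The action
is \emph{compatible} if each $g\in\G$ preserves the orientation of $S$
when $\det g=1$ and reverses it when $\det g=-1$. The symmetries of an
embedded surface always act compatibly, since they carry outward normals
to outward normals.

For a map $a$ from $S$, or from its set of joints, to $\R^3$, put
$a^g=g^{-1}\circ a\circ g$. The map is \emph{symmetric} if $a^g=a$ for
all $g\in\G$.

\subsection{Flexes of triangulated surfaces}

Let $S$ be a simplicial complex with $j$ joints and $b$ bars. A
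\emph{placement} $p$ assigns a point $p_v\in\R^3$ to each joint $v$. The
symmetric placements form a vector space $\PP$. The rigidity matrix
$R(p)$ is defined by
\[
  (R(p)u)_{vw}=(p_v-p_w)\cdot(u_v-u_w),
\]
with one row for each bar $vw$. It depends linearly on $p$. A
\emph{flex} is a solution of $R(p)u=0$, and a \emph{self-stress} is a
solution of $\omega^{\mathrm T}R(p)=0$. A flex is \emph{trivial} if it
comes from a rigid-body motion.

Let $m$ and $s$ count the internal mechanisms and the states of
self-stress of a placement that spans $\R^3$. Since $b=3j-6+6\gamma$,
Maxwell's rule reads $s-m=6\gamma$. Its symmetry extension (Fowler and
Guest, 2000) is the identity of characters
\begin{equation}\label{eq:maxwell}
  \Gamma(s)-\Gamma(m)=\Gamma(b)-\Gamma(j)\times\Gamma_{xyz}
      +\Gamma_{xyz}+\Gamma_{R_xR_yR_z}.
\end{equation}

Suppose that no face is degenerate. A flex $u$ then moves each face as a
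rigid body, with some angular velocity. List the neighbours
$w_1,\dots,w_k$ of a joint $v$ in positive cyclic order, and put
$e_i=p_{w_i}-p_v$. Let $r_i$ be the angular velocity of the face
$vw_iw_{i+1}$, with indices modulo $k$. Both $r_{i-1}\times e_i$ and
$r_i\times e_i$ equal $u_{w_i}-u_v$, so
\begin{equation}\label{eq:omega}
  r_i-r_{i-1}=\omega_i e_i
\end{equation}
for a scalar $\omega_i=\omega_{vw_i}$. Seen from $w_i$, the two faces
occur in the opposite order and the edge vector is reversed. Hence
$\omega_{vw}=\omega_{wv}$. Summing (\ref{eq:omega}) gives
$\sum_i\omega_ie_i=0$, so $\omega$ is a self-stress. This correspondence
is well known (see Crapo and Whiteley, 1982).

\subsection{Flexes of smooth surfaces}

Now let $S$ be smooth. Write $\X$ for the Fr\'echet space of symmetric
$C^\infty$ maps $X\colon S\to\R^3$. The immersions and the embeddings
form open subsets of $\X$. A subset of $\X$ is \emph{residual} if it
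contains a countable intersection of dense open sets. By Baire's
theorem such a set is dense. We write $H^k$ for the Sobolev space of
maps with square-integrable derivatives up to order $k$.

A \emph{flex} of an immersion $X$ is a map $u\colon S\to\R^3$, of class
at least $H^2$, for which the quadratic form $du\cdot dX$ vanishes. By
linear algebra at each point there is a unique \emph{rotation field} $r$
with
\[
  du=r\times dX .
\]
It is of class $H^1$, and is smooth if $u$ is smooth. The flex is
trivial exactly when $r$ is constant.

For maps $a,b\colon S\to\R^3$ define the vector-valued 2-form
\[
  \{a,b\}=(a_x\times b_y-a_y\times b_x)\,dx\wedge dy .
\]
It is independent of the local coordinates $x,y$, and
$\{a,b\}=\{b,a\}$. Since $d(du)=0$, every rotation field belongs to
\[
  K(X)=\{\,r\in H^1:\ \{r,X\}=0\,\}.
\]
We use this definition for all $X\in\X$, whether immersed or not. Put
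\[
  T(a,b,c)=\int_S a\cdot\{b,c\}.
\]
Stokes' theorem, applied to the 1-form $\det(a,b,dc)$, shows that $T$ is
symmetric in all three arguments when they are smooth. By approximation,
\begin{equation}\label{eq:sym}
  T(\xi,r,r')=\int_S r\cdot\{\xi,r'\}=\int_S r'\cdot\{\xi,r\}
\end{equation}
whenever $\xi$ is smooth and $r,r'\in H^1$.

The form $\{a^g,b^g\}$ is $(\det g)\,g^{-1}$ applied to the pull-back of
$\{a,b\}$ by $g$. It follows that $r^g\in K(X)$ for $r\in K(X)$ and
$X\in\X$. If the action is compatible, it also follows that
\begin{equation}\label{eq:inv}
  T(a^g,b^g,c^g)=T(a,b,c).
\end{equation}

\subsection{The need for restrictions}

Three examples show what cannot be expected.
\begin{enumerate}
\item Take a triangulated sphere with a fixed-point-free involution, and
  realise the involution by a half-turn. No joint or bar is unshifted,
  whereas (\ref{eq:maxwell}) requires two unshifted components in an
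  isostatic framework (Connelly et al., 2009). Every such placement
  therefore has a non-trivial flex, however fine the triangulation.
  Bricard's line-symmetric octahedron is the smallest case. This action
  is not compatible.
\item The seven-joint torus has a compatible action of ${\cal C}_7$ that
  is transitive on the joints. All its symmetric placements are planar,
  and so have out-of-plane flexes. Some local condition is thus needed
  for triangulated surfaces.
\item A smooth surface with a flat patch has non-trivial flexes, given
  by normal displacements supported in the patch. No theorem can apply
  to all smooth embedded surfaces.
\end{enumerate}

\section{Derivation of conditions on persistent flexes}\label{sec:cond}

\subsection{Triangulated surfaces}

For a flex $u$ with associated self-stress $\omega$, define a vector at
each joint by
\[
  A_v=\sum_i\omega_i\,(u_{w_i}-u_v).
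\]
Substitute $u_{w_i}-u_v=r_{i-1}\times e_i$ and
$r_{i-1}=r_0+\sum_{h<i}\omega_he_h$. Equilibrium removes the term in
$r_0$, leaving
\begin{equation}\label{eq:area}
  A_v=\sum_{h<i}\omega_h\omega_i\,e_h\times e_i .
\end{equation}
This is twice the vector area of the polygon $r_1,\dots,r_k$. The next
lemma is a standard consequence of constant rank; compare the stress
test of Connelly and Whiteley (1996).

\begin{lemma}\label{lem:disc}
Suppose that $p\in\PP$ has non-degenerate faces and maximises the rank
of $R$ over $\PP$. Then $\sum_v\xi_v\cdot A_v=0$ for every flex of $p$
and every $\xi\in\PP$.
\end{lemma}

\begin{proof}
The matrix $R(p+t\xi)$ has constant rank for small $t$. The flex $u$
therefore extends to a smooth family $u(t)$ with $R(p+t\xi)u(t)=0$.
Differentiation gives $R(p)\dot u(0)+R(\xi)u=0$. Multiplying by
$\omega^{\mathrm T}$, we obtain
$0=\omega^{\mathrm T}R(\xi)u=-\sum_v\xi_v\cdot A_v$.
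\end{proof}

\subsection{Smooth surfaces}

There is no constant-rank argument in the smooth case. In its place we
use the fact that rotation fields of different surfaces on a line in
$\X$ are orthogonal to one another.

Fix a norm on $H^1$. For $\xi\in\X$ and a positive integer $N$, let
$E(\xi,N)$ be the set of $X\in\X$ for which some $r\in K(X)$ satisfies
\begin{equation}\label{eq:bad}
  \|r\|_{H^1}\le N,\qquad |T(\xi,r,r)|\ge 1/N .
\end{equation}

\begin{lemma}\label{lem:line}
The set $E(\xi,N)$ is closed, and meets every line parallel to $\xi$ in
finitely many points. In particular it is nowhere dense.
\end{lemma}

\begin{proof}
A bounded sequence in $H^1$ has a subsequence that converges weakly in
$H^1$ and, by Rellich's theorem, strongly in $L^2$. If $r_i$ and $r_i'$
both converge to $r$ in this way, then (\ref{eq:sym}) gives
\begin{equation}\label{eq:limit}
  T(\xi,r_i,r_i')=\int_S r_i\cdot\{\xi,r_i'\}
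  \longrightarrow T(\xi,r,r).
\end{equation}

Suppose that $X_i\to X$ and that $r_i\in K(X_i)$ satisfies
(\ref{eq:bad}). Pass to a subsequence as above, with limit $r$. Then
$\{r_i,X_i\}$ converges weakly to $\{r,X\}$, so $r\in K(X)$. The first
inequality in (\ref{eq:bad}) passes to weak limits, and the second
passes to the limit by (\ref{eq:limit}). Thus $E(\xi,N)$ is closed.

Next suppose that $t_1,t_2,\dots$ are distinct, and that
$r_i\in K(X+t_i\xi)$ satisfies (\ref{eq:bad}). By (\ref{eq:sym}),
\[
  T(X+t_i\xi,r_i,r_l)=0\quad\text{and}\quad T(X+t_l\xi,r_i,r_l)=0 .
\]
Subtraction gives $T(\xi,r_i,r_l)=0$ for $i\ne l$. Pass to a subsequence
with limit $r$. Applying (\ref{eq:limit}) with $r_i'=r_{i+1}$ gives
$T(\xi,r,r)=0$. Applying it with $r_i'=r_i$ gives
$|T(\xi,r,r)|\ge1/N$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:area}
Suppose that the action is compatible. For $X$ in a residual subset of
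$\X$, every $r\in K(X)$ satisfies
\begin{equation}\label{eq:zero}
  \sum_{g\in\G}\{r^g,r^g\}=0\quad\text{almost everywhere on } S.
\end{equation}
\end{lemma}

\begin{proof}
Choose a dense sequence $\xi_n$ in $\X$. By Lemma~\ref{lem:line}, the
complement of the union of all the sets $E(\xi_n,N)$ is residual. For
$X$ in this complement and $r\in K(X)$ we have $T(\xi_n,r,r)=0$ for all
$n$. The form $\{r,r\}$ is integrable, so $T(\xi,r,r)=0$ for every
$\xi\in\X$.

Let $\eta\colon S\to\R^3$ be any smooth map. Then
$\xi=\sum_g\eta^{g^{-1}}$ is symmetric, and (\ref{eq:inv}) gives
\[
  0=T(\xi,r,r)=\sum_g T(\eta,r^g,r^g)
   =\int_S\eta\cdot\sum_g\{r^g,r^g\}.
\]
Since $\eta$ is arbitrary, (\ref{eq:zero}) follows.
\end{proof}

We shall use (\ref{eq:zero}) where the surface is a graph,
$X=(x,y,f(x,y))$. Write $r=(r_1,r_2,r_3)$. The third component of
$\{r,X\}=0$ is $\partial_xr_1+\partial_yr_2=0$. Locally, therefore,
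$r_1=w_y$ and $r_2=-w_x$ for a function $w$. The other two components
become
\begin{equation}\label{eq:r3}
  \partial_xr_3=f_xw_{xy}-f_yw_{xx},\qquad
  \partial_yr_3=f_xw_{yy}-f_yw_{xy}.
\end{equation}
Equating the mixed derivatives of $r_3$ gives the classical equation
\[
  [f,w]:=f_{xx}w_{yy}-2f_{xy}w_{xy}+f_{yy}w_{xx}=0 .
\]
The third component of $\{r,r\}$ is $[w,w]\,dx\wedge dy$. So if
$w_1,\dots,w_n$ are the functions belonging to the $n=|\G|$ fields
$r^g$, then (\ref{eq:zero}) yields
\begin{equation}\label{eq:system}
  [f,w_a]=0\quad(a=1,\dots,n),\qquad \sum_{a=1}^n[w_a,w_a]=0 .
\end{equation}
By (\ref{eq:r3}), $dr$ vanishes wherever the Hessian of $w$ vanishes.

\section{Sufficient conditions for rigid realisations}\label{sec:suff}

\subsection{Conditions for triangulated surfaces}

Call a joint $v$ \emph{fanned} in a placement if its neighbours can be
listed in cyclic order so that the determinants
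\begin{equation}\label{eq:fan}
  \det(e_1,e_h,e_i),\qquad 2\le h<i\le k,
\end{equation}
are all positive or all negative. In words, looking along one bar at
$v$, we see the others in their cyclic order and within a half-plane.
Every vertex of a convex simplicial polytope is fanned.

\begin{theorem}\label{thm:poly}
Let $\G$ act compatibly on a triangulated surface $S$. Suppose that each
joint is fanned in some symmetric placement, which may depend on the
joint. Then every symmetric placement outside a proper algebraic subset
of $\PP$ is infinitesimally rigid.
\end{theorem}

\begin{proof}
The faces at a fanned joint are non-degenerate, and its star spans
$\R^3$. Both properties therefore hold at all joints outside a proper
algebraic subset of $\PP$.

We first prove a discrete form of Blaschke's sign lemma. Suppose that
the determinants (\ref{eq:fan}) are positive, with the neighbours in
positive cyclic order. Project along $e_1$. In suitable linear
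coordinates, the images of $e_2,\dots,e_k$ are $c_i(1,\tau_i)$ with
$c_i>0$ and $\tau_2<\dots<\tau_k$, and
$\det(e_1,e_h,e_i)=c_hc_i(\tau_i-\tau_h)$. Put $\mu_i=c_i\omega_i$.
Equilibrium gives $\mu_2+\dots+\mu_k=0$. Hence, by (\ref{eq:area}),
\begin{equation}\label{eq:sign}
  e_1\cdot A_v=\sum_{2\le h<i}\mu_h\mu_i(\tau_i-\tau_h)
  =-\sum_{l=2}^{k-1}(\tau_{l+1}-\tau_l)(\mu_2+\dots+\mu_l)^2 .
\end{equation}
This is negative unless $\omega_2=\dots=\omega_k=0$, in which case
$\omega_1=0$ as well. If the determinants are negative, the same holds
with the opposite sign.

Fix a joint $v$. There is a non-empty open set $U\subset\PP$ on which
$v$ is fanned and the hypotheses of Lemma~\ref{lem:disc} hold. Take
$p\in U$ and any flex of $p$. Define $\xi\in\PP$ by
$\xi_x=\sum_{g:\,gv=x}ge_1$. Lemma~\ref{lem:disc} gives
\[
  \sum_{g\in\G}(ge_1)\cdot A_{gv}=0 .
\]
The joint $gv$ is fanned about the edge vector $ge_1$. If $\det g=-1$,
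the determinants change sign, but by compatibility the cyclic order is
also reversed. So the determinants, taken in positive cyclic order, have
the same sign at every $gv$. By (\ref{eq:sign}), no two terms of the sum
have opposite signs, and so all the terms vanish. Thus $\omega$ is zero
on every bar at $v$, and the flex moves the star of $v$ as a rigid body.

Let $R_v$ be the rigidity matrix obtained by adding bars between all
pairs of joints in the star of $v$. We have shown that $R_v$ and $R$
have the same rank on the open set $U$. Their maximum ranks over $\PP$
are therefore equal. Outside a proper algebraic subset of $\PP$, the
matrix $R$ and all the matrices $R_v$ attain this rank. There, every
flex preserves all distances within every star to first order, so it
moves every star as a rigid body. Adjacent faces then have equal angular
velocities. Since $S$ is connected, the flex is trivial.
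\end{proof}

For the trivial group the hypothesis always holds, and we recover
Fogelsanger's theorem for orientable surfaces. In general the hypothesis
follows from a condition on the mesh. Call the triangulation \emph{fine}
if the star of every joint lies in a subcomplex $D$ that is a closed
disc, and is such that each image $gD$ is equal to $D$ or disjoint from
it.

\begin{corollary}\label{cor:poly}
Let an embedded triangulated polyhedron of genus $\gamma$ have symmetry
$\G$, and suppose that its triangulation is fine. Then almost every
symmetric perturbation of it is infinitesimally rigid. The perturbed
framework has exactly $6\gamma$ states of self-stress, whose character
is the right-hand side of (\ref{eq:maxwell}). In particular, it is
isostatic when $\gamma=0$.
\end{corollary}

\begin{proof}
We must show that each joint $v$ is fanned in some symmetric placement.
Take a disc $D$ for $v$, and let $H$ be the subgroup that preserves $D$.
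Coning off the boundary of $D$ gives a triangulated sphere on which $H$
acts. Mani (1971) proved that every 3-connected planar graph is the
graph of a convex polytope whose isometries realise all automorphisms of
the graph. So this sphere has a convex realisation on which $H$ acts by
linear isometries.

We now have two representations of $H$ on $\R^3$, each arising from an
embedded polyhedron that contains $D$. We claim that their characters
agree. An element $h\ne1$ of $H$ fixes a point $x$ of $D$. In either
polyhedron, a small sphere about $x$ cuts the surface in an invariant
simple closed curve.

If $h$ reverses orientation, it fixes a point of this curve. It is then
an improper isometry with a fixed line, so it is a reflection, with
trace $1$. If $h$ preserves orientation, it is a rotation. It has no
fixed point on the curve, and $x$ is interior to $D$. It preserves both
sides of the curve, so each side contains a pole of the rotation. The
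curve therefore winds once about the axis. Up to sign, the angle of the
rotation is $2\pi$ times the rotation number of $h$ on the curve, which
is determined by the action on $D$. This proves the claim.

The two representations are therefore linearly equivalent. Use an
equivalence to transfer the convex placement of $D$. Extend it to the
images of $D$ by symmetry, and put all remaining joints at the origin.
This placement is symmetric and $v$ is fanned in it. Now
Theorem~\ref{thm:poly} gives $m=0$, and the remaining statements follow
from (\ref{eq:maxwell}).
\end{proof}

\subsection{Conditions for smooth surfaces}

For smooth surfaces no local hypothesis is needed.

\begin{theorem}\label{thm:smooth}
Let a finite point group $\G$ act smoothly and compatibly on a closed
connected oriented surface $S$. There is a residual subset of $\X$ in
which every immersion $X$ has the following properties.
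\begin{enumerate}
\item Every smooth member of $K(X)$ is constant. Hence every smooth flex
  of $X$ is trivial.
\item If all elements of $\G$ have order at most two, and in particular
  if $\G$ is trivial, then every member of $K(X)$ is constant. Hence
  every flex of class $H^2$, and so every flex of class $C^2$, is
  trivial.
\end{enumerate}
\end{theorem}

Thus every smooth closed embedded surface can be approximated, with all
derivatives and with any finite group of its symmetries retained, by
infinitesimally rigid ones.

The proof needs three local lemmas. The first says that a generic
surface does not satisfy a prescribed algebraic differential equation.

\begin{lemma}\label{lem:jets}
Let $P$ be a non-zero polynomial in the partial derivatives, of order at
most $k$, of a function $f(x,y)$, where $k\ge1$. For $X$ in a residual
subset of $\X$, almost every point of $S$ has a neighbourhood whose
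image is a graph $z=f(x,y)$ on which $P\ne0$.
\end{lemma}

\begin{proof}
The points of $S$ with non-trivial stabiliser form a closed null set.
Cover its complement by countably many closed coordinate discs, each
disjoint from its images under the non-identity elements of $\G$. It is
enough to treat one such disc $D$.

Let $J$ be the Jacobian of the first two components of $X$ in the
coordinates of $D$. Where $J\ne0$ the image is locally a graph, and the
derivatives of $f$ are polynomials in those of $X$, divided by powers of
$J$. Multiplying $P$ by a high power of $J$ gives a non-zero polynomial
$\widetilde P$ in the derivatives of $X$, which is non-zero exactly when
$J\ne0$ and $P\ne0$.

Let $Z(X)$ be the zero set of $\widetilde P$ in $D$. It is compact, and
any neighbourhood of it contains $Z(X')$ for all $X'$ near $X$. So for
each $N$, the set of $X$ for which $Z(X)$ has area less than $1/N$ is
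open.

This set is also dense. By cutting off and symmetrising, we can find a
finite-dimensional space $L\subset\X$ whose restrictions to $D$ are the
polynomial maps of degree at most $k$. For fixed $X$ and a fixed point
of $D$, the value of $\widetilde P$ on $X+\lambda$ is a non-zero
polynomial in $\lambda\in L$. By Fubini's theorem, $Z(X+\lambda)$ is
null for almost every $\lambda$. Intersecting the dense open sets over
all $N$ proves the lemma.
\end{proof}

The second lemma shows that the system (\ref{eq:system}) is
overdetermined for a generic $f$.

\begin{lemma}\label{lem:over}
For each $n\ge1$ there is a non-zero polynomial $P_n$, in the
derivatives of $f$ of order at most $4n+3$, with the following property.
If smooth real functions $f,w_1,\dots,w_n$ satisfy (\ref{eq:system})
near a point at which $P_n\ne0$, then the Hessians of all the $w_a$
vanish at that point.
\end{lemma}

\begin{proof}
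Regard (\ref{eq:system}) as a system of $n+1$ equations
$F(V_{xx},V_{xy},V_{yy})=0$ for the $n+1$ functions
$V=(f,w_1,\dots,w_n)$. Let $M=\partial F/\partial V_{xx}$, a square
matrix. A vector $(\phi,\psi_1,\dots,\psi_n)$ in the kernel of $M$
satisfies
\[
  (w_a)_{yy}\,\phi+f_{yy}\,\psi_a=0\quad(a=1,\dots,n),\qquad
  \sum_a (w_a)_{yy}\,\psi_a=0 .
\]
These equations imply $\phi\sum_a (w_a)_{yy}^2=0$. So $M$ is invertible
at any point where $f_{yy}\ne0$ and some $(w_a)_{yy}\ne0$.

Consider such a point, and put $k=4n+3$. Apply
$\partial_x^i\partial_y^l$ to the system, where $1\le i+l\le k-2$. The
result expresses $M\,\partial_x^{i+2}\partial_y^lV$ as a polynomial in
derivatives of $V$ that either have lower total order, or have the same
total order and fewer differentiations in $x$. By induction, every
derivative of $V$ of order at most $k$ at the point is a fixed rational
function of the following data:
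\[
  V_{xx},\qquad \partial_y^lV\ \ (0\le l\le k),\qquad
  \partial_x\partial_y^lV\ \ (0\le l\le k-1).
\]
The denominators are powers of $\det M$.

The data consist of $(n+1)(2k+2)$ numbers. The function $f$ has
$(k+1)(k+2)/2$ derivatives of order at most $k$, and this is the larger
number because $k+2>4(n+1)$. The rational functions that give the
derivatives of $f$ are therefore algebraically dependent. So there is a
non-zero polynomial $P'$ in these derivatives, depending only on $n$,
that vanishes for every solution at every point where $M$ is invertible.

Consequently, if $f_{yy}P'\ne0$ at a point, then all $(w_a)_{yy}$ vanish
there. Let $P''$ be obtained from $P'$ by exchanging $x$ and $y$. If
$f_{xx}P''\ne0$, then all $(w_a)_{xx}$ vanish in the same way. If also
$f_{xy}\ne0$, the equation $[f,w_a]=0$ gives $(w_a)_{xy}=0$. We may thus
take $P_n=f_{xx}f_{xy}f_{yy}P'P''$.
\end{proof}

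The third lemma treats a single field of low regularity. Let $f_2$ and
$f_3$ be the quadratic and cubic forms given by the second and third
derivatives of $f$. Let $Q$ be the product of $f_{xx}f_{yy}-f_{xy}^2$
and the resultant of $f_2$ and $f_3$. This is a non-zero polynomial in
the derivatives of $f$.

\begin{lemma}\label{lem:weak}
Let $X$ be a smooth graph on which $Q\ne0$. If $r\in H^1$ satisfies
$\{r,X\}=0$ and $\{r,r\}=0$, then $dr=0$ almost everywhere.
\end{lemma}

\begin{proof}
The statement is local. Suppose first that the Hessian of $f$ is
definite. We have $[f,w]=0$ and $[w,w]=0$ almost everywhere, with
$w\in H^2$. At any such point, choose linear coordinates in which the
Hessian of $f$ is plus or minus the identity. The Hessian of $w$ then
has zero trace and zero determinant, so it vanishes. Hence $dr=0$.

Otherwise the curvature is negative, and we may work in a rectangle of
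asymptotic coordinates $(s,t)$. If $\nu$ is the unit normal, then
$X_{st}\cdot\nu\ne0$ and
\[
  X_{ss}=AX_s+BX_t,\qquad X_{tt}=CX_s+DX_t
\]
for smooth functions $A,B,C,D$. We claim that $B$ and $C$ never vanish.
The projection $c$ of an asymptotic curve to the $xy$-plane satisfies
$f_2(c',c')=0$. Differentiating gives
$f_3(c',c',c')+2f_2(c',c'')=0$. If $B$ or $C$ vanished, then $c''$ would
be parallel to $c'$ for the corresponding curve. The forms $f_2$ and
$f_3$ would have the common zero $c'$, contrary to $Q\ne0$.

The equation $\{r,X\}=0$ reads $r_s\times X_t=r_t\times X_s$. It implies
that $r_s$ and $r_t$ are tangent to the surface, and that
\[
  r_s=\lambda X_s+\alpha X_t,\qquad r_t=\beta X_s-\lambda X_t
\]
with $\lambda,\alpha,\beta$ locally square-integrable. Now equate the
distributions $(r_s)_t$ and $(r_t)_s$. The normal component gives
$2\lambda X_{st}\cdot\nu=0$, so $\lambda=0$. The tangential components
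then give
\begin{equation}\label{eq:codazzi}
  \alpha_t+D\alpha=B\beta,\qquad \beta_s+A\beta=C\alpha .
\end{equation}
The condition $\{r,r\}=0$ says that $\alpha\beta=0$ almost everywhere.

Choose a smooth positive function $\rho$ with $\rho_t=D\rho$. Then
$(\rho\alpha)_t=\rho B\beta$. For almost every $s$, the function
$\rho\alpha$ is therefore absolutely continuous in $t$, and
\[
  \bigl((\rho\alpha)^2\bigr)_t=2\rho^2B\alpha\beta=0 .
\]
So, up to a null set, the set where $\alpha\ne0$ is a union of complete
lines $s=\text{constant}$ of the rectangle. In the same way, the set
where $\beta\ne0$ is a union of complete lines $t=\text{constant}$. The
two sets meet in a null set, so one of them is null. Thus one of
$\alpha$ and $\beta$ vanishes almost everywhere. Since $B$ and $C$ are
nowhere zero, (\ref{eq:codazzi}) shows that the other vanishes too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
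Put $n=|\G|$. Intersect the residual set of Lemma~\ref{lem:area} with
the residual set that Lemma~\ref{lem:jets} gives for the polynomial
$P_nQ$. Let $X$ be an immersion in the intersection.

(i) Let $r\in K(X)$ be smooth. Near almost every point the surface is a
graph with $P_n\ne0$, and the functions belonging to the fields $r^g$
satisfy (\ref{eq:system}). By Lemma~\ref{lem:over}, $dr$ vanishes at
almost every point. Hence $r$ is constant.

(ii) The maps $r\mapsto r^g$ are commuting involutions of $K(X)$. So
$K(X)$ is spanned by fields that satisfy $r^g=\pm r$ for each $g$. For
such a field, (\ref{eq:zero}) reduces to $\{r,r\}=0$.
Lemma~\ref{lem:weak} applies on an open set of full measure, and shows
that $dr=0$ almost everywhere. Hence $r$ is constant.
\end{proof}

The theorem has consequences for finite motions and for statics. A
\emph{membrane self-stress} of $X$ is a smooth $\R^3$-valued 1-form
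$\sigma=\sigma_1\,dx+\sigma_2\,dy$, giving the force transmitted across
curves in the surface, that satisfies
\[
  d\sigma=0,\qquad \sigma_1\times X_y=\sigma_2\times X_x .
\]
These equations express the balance of forces and of moments.

\begin{corollary}\label{cor:smooth}
Let $X$ be an immersion in the residual set of
Theorem~\ref{thm:smooth}.
\begin{enumerate}
\item Let $X_t$ be a smooth family of immersions, not necessarily
  symmetric, that all induce the same metric as $X_0=X$. Then the
  squared distance in $\R^3$ between the images of any two points of $S$
  is stationary to infinite order at $t=0$. If the family is analytic in
  $t$, it is a rigid-body motion.
\item The membrane self-stresses of $X$ form a space of dimension at
  most $6\gamma$. In particular, a generic smooth sphere with given
  symmetry has neither a non-trivial smooth flex nor a non-zero
  self-stress.
\end{enumerate}
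\end{corollary}

\begin{proof}
(i) Suppose that, after composition with a smooth family of rigid-body
motions, $X_t=X+t^ku+O(t^{k+1})$ with $k\ge1$. The coefficient of $t^k$
in the metric is $2\,du\cdot dX$, so $u$ is a smooth flex. It is
trivial, and can be removed by a further family of rigid-body motions.
By induction on $k$, all squared distances are stationary to every
order. If they are analytic in $t$, they are constant.

(ii) If a self-stress is exact, say $\sigma=dr$, then $r$ is a smooth
member of $K(X)$, and so $\sigma=0$. The space of self-stresses
therefore injects into the first de Rham cohomology of $S$ with
coefficients in $\R^3$, which has dimension $6\gamma$.
\end{proof}

The bound $6\gamma$ is the number given by Maxwell's rule for a rigid
triangulation of the same surface.

In infinite dimensions, infinitesimal rigidity does not by itself
prevent a continuous flex. That would require a quantitative form of
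Lemma~\ref{lem:line}, which we do not have. We record the remaining step
as a conjecture.

\begin{conj}
A generic smooth closed surface with given finite symmetry admits no
non-trivial isometric deformation that is continuous in the $C^\infty$
topology.
\end{conj}

We also do not know whether fineness can be dropped from
Corollary~\ref{cor:poly}, or whether Theorem~\ref{thm:smooth}(ii) holds
for all point groups.

\section*{References}

Alexandrov, A.D., 1938. On a class of closed surfaces. Matematicheskii
Sbornik 4, 69--77.\\[6pt]
Blaschke, W., 1921. \"Uber affine Geometrie XXIX: Die Starrheit der
Eifl\"achen. Mathematische Zeitschrift 9, 142--146.\\[6pt]
Bricard, R., 1897. M\'emoire sur la th\'eorie de l'octa\`edre
articul\'e. Journal de Math\'ematiques Pures et Appliqu\'ees 3,
113--148.\\[6pt]
Cohn-Vossen, S., 1929. Unstarre geschlossene Fl\"achen. Mathematische
Annalen 102, 10--29.\\[6pt]
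Connelly, R., 1977. A counterexample to the rigidity conjecture for
polyhedra. Publications Math\'ematiques de l'IH\'ES 47, 333--338.\\[6pt]
Connelly, R., Fowler, P.W., Guest, S.D., Schulze, B. and Whiteley, W.J.,
2009. When is a symmetric pin-jointed framework isostatic? International
Journal of Solids and Structures 46, 762--773.\\[6pt]
Connelly, R. and Whiteley, W., 1996. Second-order rigidity and prestress
stability for tensegrity frameworks. SIAM Journal on Discrete
Mathematics 9, 453--491.\\[6pt]
Crapo, H. and Whiteley, W., 1982. Statics of frameworks and motions of
panel structures, a projective geometric introduction. Structural
Topology 6, 43--82.\\[6pt]
Cruickshank, J., Jackson, B. and Tanigawa, S., 2025. Rigidity of
symmetric simplicial complexes and the lower bound theorem. Forum of
Mathematics, Sigma 13.\\[6pt]
Dehn, M., 1916. \"Uber die Starrheit konvexer Polyeder. Mathematische
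Annalen 77, 466--473.\\[6pt]
Fogelsanger, A., 1988. The Generic Rigidity of Minimal Cycles. PhD
thesis, Cornell University.\\[6pt]
Fowler, P.W. and Guest, S.D., 2000. A symmetry extension of Maxwell's
rule for rigidity of frames. International Journal of Solids and
Structures 37, 1793--1804.\\[6pt]
Gluck, H., 1975. Almost all simply connected closed surfaces are rigid.
In: Geometric Topology, Lecture Notes in Mathematics 438, Springer,
225--239.\\[6pt]
Ivanova-Karatopraklieva, I. and Sabitov, I.Kh., 1995. Bending of
surfaces, Part II. Journal of Mathematical Sciences 74,
997--1043.\\[6pt]
Mani, P., 1971. Automorphismen von polyedrischen Graphen. Mathematische
Annalen 192, 279--303.\\[6pt]
Nirenberg, L., 1963. Rigidity of a class of closed surfaces. In:
Nonlinear Problems, University of Wisconsin Press, 177--193.\\[6pt]
Spivak, M., 1979. A Comprehensive Introduction to Differential Geometry,
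Volume 5, 2nd edition. Publish or Perish.\\[6pt]
Uhlenbeck, K., 1976. Generic properties of eigenfunctions. American
Journal of Mathematics 98, 1059--1078.

\end{document}
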